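\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand\Ad{\operatorname{Ad}}
\newcommand\Span{\operatorname{Span}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\tr{\operatorname{tr}}
\newcommand\spec{\operatorname{sp}}
\newcommand\ran{\operatorname{ran}}
\newcommand\M{\mathbb{M}}
\newcommand\fA{\mathfrak{A}}
\newcommand\cA{\mathcal{A}}
\newcommand\fH{\mathfrak{H}}

\begin{document}
\title[Exact Matrix Models for Reduced Free Products]{Exact Matrix Models for Reduced Free Products of Finite Dimensional $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finitely many self-adjoint polynomials in a tracial reduced free product of finite dimensional $C^*$-algebras always have a matrix model with no eigenvalue outside their spectra. For rational weights the model can also reproduce any finite number of moments exactly. In particular, the infinite dimensional simple products of two such algebras are not finitely presented.
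\end{abstract}

\maketitle

\section{Introduction and Definitions}

Reduced free products go back to Avitzour (\cite{A82}) and Voiculescu (\cite{V85}). This paper is about how well they can be imitated by matrices. Only tracial states will occur, and we begin by fixing the terminology.

\begin{defi}
A tracial $C^*$-probability space is a pair $(A,\tau)$, where $A$ is a unital $C^*$-algebra and $\tau$ is a faithful tracial state. We write $A^\circ=\ker\tau$. Given unital $C^*$-subalgebras $A_1,\dots,A_d$ of $A$, a reduced word of length $m\geq1$ is a product $c_1\cdots c_m$ with $c_l\in A_{i_l}^\circ$ and $i_l\neq i_{l+1}$. The subalgebras are free if $\tau$ vanishes on all reduced words.
\end{defi}

The reduced free product $(\fA,\tau)=(A_1,\tau_1)*\dots*(A_d,\tau_d)$ is the tracial $C^*$-probability space generated by free copies of the $(A_i,\tau_i)$. For faithfulness of $\tau$ see \cite{D98}. Let $\cA\subset\fA$ be the $*$-algebra generated by the $A_i$. It is the $\tau$-orthogonal direct sum of $\mathbb{C}1$ and of the alternating tensor products of the spaces $A_i^\circ$. Hence $\cA$ is the algebraic free product, and a unital $*$-homomorphism on $\cA$ may be prescribed arbitrarily on each $A_i$.

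\begin{defi}
A polynomial is an element $P$ of $\M_k\otimes\cA$, for some $k$. Its norm $\|P\|$ and its spectrum $\spec(P)$ are taken in $\M_k\otimes\fA$. A matrix model of size $N$ is a unital $*$-homomorphism $\pi:\cA\rightarrow\M_N$. We write $\pi(P)$ for $(\mathrm{id}\otimes\pi)(P)$.
\end{defi}

\begin{example}
For the group algebras of finite groups $G$ and $H$, with their canonical traces, $\fA=C^*_r(G*H)$ and $\cA=\mathbb{C}[G*H]$. A matrix model is then a finite dimensional unitary representation of $G*H$.
\end{example}

We will recognize reduced free products by the following fact:

\begin{lemma}[\cite{DR98}]\label{DR}
Free unital $C^*$-subalgebras of a tracial $C^*$-probability space generate a copy of their reduced free product.
\end{lemma}

Matrix models entered the subject with the discovery of Voiculescu (\cite{V91}) that independent random matrices have asymptotically free moments. Haagerup and Thorbj{\o}rnsen (\cite{HT05}) proved that for Gaussian matrices the norms of polynomials converge too. Convergence of both moments and norms is called strong convergence. It was extended to Haar unitaries by Collins and Male (\cite{CM14}) and to random permutations by Bordenave and Collins (\cite{BC19}); see \cite{CGTV} for a more recent approach. We will use:

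\begin{thm}[\cite{CM14}]\label{CM}
Let $Y_n$ be tuples of matrices of strictly increasing sizes, converging strongly to a tuple $y$ in a tracial $C^*$-probability space. Let $U_n$ be Haar distributed unitary matrices of the same sizes. Then almost surely $(Y_n,U_n)$ converges strongly to $(y,u)$, where $u$ is a Haar unitary free from $y$.
\end{thm}

{\em Note:} Let $A$ and $B$ be finite dimensional. Embed them, unitally and preserving the traces, in a finite dimensional tracial $C^*$-probability space $D$, for instance $A\otimes B$. Choose faithful unital representations $\rho_n$ of $D$, of strictly increasing sizes, whose normalized traces tend to the trace of $D$. By Theorem \ref{CM} and Lemma \ref{DR} there are unitaries $U_n$ such that the models
\begin{equation}\label{models}
\pi_n|_A=\rho_n|_A,\qquad \pi_n|_B=\Ad(U_n)\circ\rho_n|_B
\end{equation}
satisfy $\tr(\pi_n(x))\rightarrow\tau(x)$ for $x\in\cA$ and $\|\pi_n(P)\|\rightarrow\|P\|$ for all polynomials $P$. Matrix coefficients are allowed because every subsequence of the $\pi_n$ embeds $\fA$ in the corresponding quotient $\prod\M_{N}/\bigoplus\M_{N}$.

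\section{Statement of the Main Result and Preliminaries}

Throughout, $\Tr$ is the usual trace and $\tr$ the normalized trace of a matrix. We put $E=\mathrm{id}\otimes\tau:\M_k\otimes\fA\rightarrow\M_k$, and we regard $\M_k$ and $\fA$ as commuting subalgebras of $\M_k\otimes\fA$. A trace on a finite dimensional algebra has \emph{rational weights} if it is rational on all projections.

A matrix model hardly ever extends to $\fA$. This is a consequence of the description of the ideals, due to Dykema (\cite{D99}) for abelian factors and to Ivanov in general:

\begin{thm}[\cite{I06}]\label{Iv}
Let $A=\bigoplus_i\M_{n_i}$ and $B=\bigoplus_j\M_{m_j}$ have faithful traces, which give the summands the weights $\alpha_i$ and $\beta_j$. Assume $\dim(A),\dim(B)\geq2$ and $\dim(A)+\dim(B)\geq5$. Then their reduced free product $\fA$ has a simple closed ideal of finite codimension. Moreover $\fA$ is simple if and only if $\frac{\alpha_i}{n_i^2}+\frac{\beta_j}{m_j^2}<1$ for all $i,j$.
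\end{thm}

For the recent classification of free products by $K$-theory see \cite{ELN}.

When $\fA$ is one of these simple algebras, every matrix model violates some inequality $\|\pi(P)\|\leq\|P\|$. Strong convergence says that finitely many of these inequalities can be satisfied up to an error $\varepsilon$. We ask whether they can be satisfied with no error. This is the analogue of the step from almost Ramanujan graphs to Ramanujan graphs.

Exact results are known for particular polynomials. Marcus, Spielman and Srivastava proved:

\begin{thm}[\cite{MSS15}]\label{MSS}
The edges of a finite connected graph can be given signs so that the largest eigenvalue of the signed adjacency matrix is at most the spectral radius of the universal covering tree.
\end{thm}

Their method of interlacing polynomials was extended to other coverings in \cite{HPS18} and to additive products of graphs in \cite{MO20}. It controls one outer edge of the spectrum. Huang, McKenzie and Yau (\cite{HMY}) control both edges for the adjacency matrix of a regular graph. In another direction, the norm of a polynomial in the \emph{full} $C^*$-algebra of a free group is attained in a finite dimensional representation (\cite{FNT14}).

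Our result covers arbitrary polynomials, any finite number of them at once, and all gaps of their spectra:

\begin{thm}\label{main}
Let
\begin{equation*}
(\fA,\tau)=(A_1,\tau_1)*\dots*(A_d,\tau_d),
\end{equation*}
where the $A_i$ are finite dimensional and the $\tau_i$ are faithful tracial states. Let $P_1,\dots,P_r$ be self-adjoint polynomials, let $F\subset\cA$ be finite and let $\varepsilon>0$. Then there is a matrix model $\pi$ such that:

(1) $\spec(\pi(P_j))\subset\spec(P_j)$ for $j=1,\dots,r$.

(2) $|\tr(\pi(x))-\tau(x)|<\varepsilon$ for all $x\in F$.

\noindent If the $\tau_i$ have rational weights, then (2) can be replaced by

(2$'$) $\tr(\pi(x))=\tau(x)$ for all $x\in F$.

\noindent In that case the size of $\pi$ can be any sufficiently large multiple of an integer $N_0$ which depends only on the $(A_i,\tau_i)$.
\end{thm}

{\em Note:} For a polynomial $P$ which is not self-adjoint, put $P^*P$ on the list and put the entries of a high power of $P^*P$ in $F$. Since $\tau$ is faithful, we can thus arrange
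\begin{equation}\label{norms}
\|P\|-\varepsilon\leq\|\pi(P)\|\leq\|P\|
\end{equation}
for finitely many arbitrary polynomials. Conditions (1) and (2$'$) together are a noncommutative form of the equal weight quadrature formulas of \cite{SZ84}.

Call $\fA$ \emph{finitely presented} if there are finitely many polynomials $P_j$ and numbers $c_j$ such that a unital $*$-representation $\pi$ of $\cA$ extends to $\fA$ exactly when $\|\pi(P_j)\|\leq c_j$ for all $j$.

\begin{cor}\label{fp}
Under the assumptions of Theorem \ref{Iv}, $\fA$ is not finitely presented.
\end{cor}

\begin{cor}\label{groups}
Let $\Gamma$ be a finitely generated virtually free group. Given finitely many self-adjoint matrices $P_j$ over $\mathbb{C}[\Gamma]$ and a finite set $S\subset\Gamma\setminus\{1\}$, there is a finite dimensional unitary representation $\pi$ of $\Gamma$ whose character vanishes on $S$ and such that $\spec(\pi(P_j))\subset\spec(\lambda(P_j))$, where $\lambda$ is the regular representation.

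In particular, the edges of any finite connected graph can be labelled by unitary matrices so that every eigenvalue of the twisted adjacency matrix lies in the spectrum of the universal covering tree.
\end{cor}

The proof also removes the error term in the setting of \cite{HT05}:

\begin{thm}\label{sa}
Let $x_1,\dots,x_d$ be free self-adjoint elements of a tracial $C^*$-probability space. Suppose that finitely many self-adjoint noncommutative polynomials $P_j$ with matrix coefficients satisfy $P_j(x_1,\dots,x_d)\geq0$. Then there are self-adjoint matrices $X_1,\dots,X_d$ with $P_j(X_1,\dots,X_d)\geq0$ for all $j$. Any finite number of their joint moments can be taken arbitrarily close to those of $x_1,\dots,x_d$.
\end{thm}

For semicircular elements the spectrum of a self-adjoint polynomial has finitely many components (\cite{HST06}), so Theorem \ref{sa} again gives inclusion of spectra.

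Our models are not permutation models, and we do not settle the corresponding question for coverings of graphs. The finiteness of the list $P_1,\dots,P_r$ is essential; see Proposition \ref{sharp}.

\section{Beginning of the Proof - A Special Case}

In this section $(\fA,\tau)=(A,\tau_A)*(B,\tau_B)$ with $A$ and $B$ finite dimensional. We treat a single polynomial of the form
\begin{equation}\label{Lambda}
\Lambda=(1+X)^{-1}+(1+Y)^{-1}-1,
\end{equation}
where $X\in\M_k\otimes A$ and $Y\in\M_k\otimes B$ are self-adjoint, $E(X)=E(Y)=0$, and $1+X$ and $1+Y$ are positive and invertible. Such elements are familiar from Haagerup's treatment of the $R$-transform (\cite{H97}).

We will see that $\Lambda\geq0$. If $\Lambda$ is invertible, strong convergence makes it positive in the models \eqref{models}. Otherwise we will conjugate $B$ by a unitary of $\fA$ close to $1$, in such a way that the whole spectrum of $\Lambda$ moves to the right of $0$.

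Let $\fH=L^2(\fA,\tau)$, with cyclic vector $\Omega$. Let $p_A$ be the projection onto the closed span of the reduced words whose leftmost letter is in $A^\circ$, and define $p_B$ likewise. Put $q_A=1-p_A$ and $q_B=1-p_B$. Then $p_Ap_B=0$, and
\begin{equation}\label{compress}
q_ATq_A=E(T)q_A\quad(T\in\M_k\otimes A),\qquad q_BTq_B=E(T)q_B\quad(T\in\M_k\otimes B).
\end{equation}
In particular $A^\circ$ maps $\ran q_A$ into $\ran p_A\subset\ran q_B$, and $B^\circ$ maps $\ran q_B$ into $\ran p_B\subset\ran q_A$.

A \emph{ground state} is a state $\varphi$ on $\M_k\otimes\fA$ with $\varphi(\Lambda)=0$. We study it by extending it to the projections above, an idea used for free groups by Paschke (\cite{P01}). Inner products are linear in the first variable.

\begin{lemma}\label{ground}
We have $\Lambda\geq0$. Every ground state is given by a unit vector $\xi$ in a representation of $\M_k\otimes\mathbb{B}(\fH)$, such that $\xi_A=p_A\xi$ and $\xi_B=p_B\xi$ are nonzero and
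\begin{equation}\label{xi}
\xi=\xi_A+\xi_B,\qquad \xi_A=X\xi_B,\qquad \xi_B=Y\xi_A.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{compress}, $q_A(1+X)q_A=q_A$. So $(1+X)^{1/2}q_A$ is a contraction, which gives $q_A\leq(1+X)^{-1}$. The same holds for $B$. Therefore
$$\Lambda=\big((1+X)^{-1}-q_A\big)+\big((1+Y)^{-1}-q_B\big)+(1-p_A-p_B)$$
is a sum of three positive operators.

Extend a ground state to $\M_k\otimes\mathbb{B}(\fH)$ and let $\xi$ be the GNS vector. Each of the three operators annihilates $\xi$. Hence $\xi=\xi_A+\xi_B$, $(1+X)^{-1}\xi=\xi_B$ and $(1+Y)^{-1}\xi=\xi_A$. This is \eqref{xi}. If one of $\xi_A,\xi_B$ were zero, both would be.
\end{proof}

Fix a ground state $\varphi$ and these vectors. For $h\in\cA$ put
\begin{equation}\label{D}
D_\varphi(h)=\varphi\big(i[h,(1+Y)^{-1}]\big)=i\langle h\xi_A,\xi_B\rangle-i\langle h\xi_B,\xi_A\rangle.
\end{equation}
The second equality follows from $(1+Y)^{-1}\xi=\xi_A$. For self-adjoint $h$ this real number is the first order change of $\varphi(\Lambda)$ when $B$ is conjugated by $e^{ith}$. Our aim is to prove that $D_\varphi$ does not vanish on all long words.

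Choose orthonormal bases $\{a_i\}$ of $A^\circ$ and $\{b_j\}$ of $B^\circ$ consisting of self-adjoint elements. Write
$$X=\sum_ix_i\otimes a_i,\qquad Y=\sum_jy_j\otimes b_j,$$
with $x_i,y_j\in\M_k$ self-adjoint. Define nonzero positive matrices $C_A,C_B$ and matrices $\dot x_i,\dot y_j$ by requiring, for all $M\in\M_k$,
\begin{align*}
\Tr(MC_A)&=\langle M\xi_A,\xi_A\rangle,&\Tr(M\dot x_i)&=\langle Ma_i\xi_A,\xi_A\rangle,\\
\Tr(MC_B)&=\langle M\xi_B,\xi_B\rangle,&\Tr(M\dot y_j)&=\langle Mb_j\xi_B,\xi_B\rangle.
\end{align*}
For $T\in\M_k\otimes A$, equations \eqref{compress} and \eqref{xi} and the trace property give
$$\langle T\xi_A,\xi_A\rangle=\Tr(E(XTX)C_B)=(\Tr\otimes\tau)(TXC_BX).$$
From this and its counterpart for $B$ we get
\begin{equation}\label{C}
\begin{aligned}
C_A&=E(XC_BX)=\sum_ix_iC_Bx_i,&\qquad \dot x_i&=E(a_iXC_BX),\\
C_B&=E(YC_AY)=\sum_jy_jC_Ay_j,&\qquad \dot y_j&=E(b_jYC_AY).
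\end{aligned}
\end{equation}

\begin{lemma}\label{formula}
Let $w=c_1\cdots c_{2m}$, where $c_l$ is one of the $a_i$ for odd $l$ and one of the $b_j$ for even $l$. Put $(z_l,\dot z_l)=(x_i,\dot x_i)$ if $c_l=a_i$, and $(z_l,\dot z_l)=(y_j,\dot y_j)$ if $c_l=b_j$. Then
$$iD_\varphi(w)=\sum_{l=1}^{2m}\Tr(z_{2m}\cdots z_{l+1}\,\dot z_l\,z_{l-1}\cdots z_1).$$
\end{lemma}

\begin{proof}
By the remark after \eqref{compress}, $w\xi_A\in\ran p_A$. So $\langle w\xi_A,\xi_B\rangle=0$ and $iD_\varphi(w)=\langle w\xi_B,\xi_A\rangle$.

Put $(\xi_l,p_l)=(\xi_A,p_A)$ for odd $l$ and $(\xi_l,p_l)=(\xi_B,p_B)$ for even $l$. Equations \eqref{compress} and \eqref{xi} give two rules:

(a) $c_l\xi_l=z_l\xi_{l-1}+p_lc_l\xi_l$.

(b) $\langle c_l\zeta,\xi_l\rangle=\langle z_l\zeta,\xi_{l+1}\rangle$ whenever $p_l\zeta=0$.

\noindent The matrices $z_l$ commute with the letters and with the projections. Applying (a) from the right end of $w$, we obtain
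$$w\xi_B=z_{2m}\cdots z_1\xi_B+\sum_{l=1}^{2m}c_1\cdots c_{l-1}\,z_{2m}\cdots z_{l+1}\,p_lc_l\xi_l.$$
The first term is orthogonal to $\xi_A=\xi_1$. In the $l$-th summand, for each $s<l$, the vector to the right of $c_s$ lies in $\ran p_{s+1}$. So we may apply (b) $l-1$ times. The inner product of this summand with $\xi_1$ becomes
$$\langle z_{l-1}\cdots z_1z_{2m}\cdots z_{l+1}c_l\xi_l,\xi_l\rangle=\Tr(z_{l-1}\cdots z_1z_{2m}\cdots z_{l+1}\dot z_l).$$
This proves the lemma.
\end{proof}

To rule out cancellation among these traces we need some linear algebra. The commutation relation in the next proof is the standard one for fixed points of completely positive maps (compare \cite{CE77}).

\begin{lemma}\label{cp}
Let $K_\gamma,\dot K_\gamma\in\M_n$ be finitely many matrices. Define linear maps on $\M_n$ by
$$\Psi(M)=\sum_\gamma K_\gamma MK_\gamma^*,\qquad \dot\Psi(M)=\sum_\gamma\dot K_\gamma MK_\gamma^*.$$
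Suppose that $\Psi(C)=C$ for a positive invertible $C$, and that $\omega(\dot\Psi(C))>0$ for every state $\omega$ with $\omega\circ\Psi=\omega$. Then the trace of the linear map $\dot\Psi\Psi^m$ is nonzero for infinitely many $m$.
\end{lemma}

\begin{proof}
Replace $K_\gamma$ by $C^{-1/2}K_\gamma C^{1/2}$, and do the same with $\dot K_\gamma$. This conjugates $\Psi$ and $\dot\Psi$ by one order isomorphism, so we may assume $C=1$. The Ces\`aro means of the powers of $\Psi$ then converge to a unital completely positive projection $\Pi$ onto the space $\mathcal F$ of fixed points of $\Psi$.

Call a matrix $\sigma$ invariant if $\sum_\gamma K_\gamma^*\sigma K_\gamma=\sigma$. The density matrix $\rho$ of the state $\tr\circ\,\Pi$ is invariant. Since $\Pi(M^*M)\geq M^*M$ for $M\in\mathcal F$, the formula $(M,M')=\Tr(\rho M'^*M)$ defines an inner product on $\mathcal F$.

For $M\in\mathcal F$ we have
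$$\sum_\gamma\Tr\big(\rho\,(MK_\gamma^*-K_\gamma^*M)^*(MK_\gamma^*-K_\gamma^*M)\big)=\Tr\big(\rho\,(\Psi(M^*M)-M^*M)\big)=0.$$
Thus $MK_\gamma^*\rho^{1/2}=K_\gamma^*M\rho^{1/2}$ for all $\gamma$. It follows that $\rho M^*$ and $M\rho M^*$ are invariant, and
$$(\Pi\dot\Psi(M),M)=\Tr(\rho M^*\dot\Psi(M))=\sum_\gamma\Tr(M^*\dot K_\gamma K_\gamma^*M\rho)=\Tr(M\rho M^*\dot\Psi(1)).$$
For $M\neq0$ the matrix $M\rho M^*$ is positive and nonzero, so this number is strictly positive by assumption.

The map $\Pi\dot\Psi$ has its range in $\mathcal F\neq0$. Summing over an orthonormal basis of $\mathcal F$, we see that its trace is strictly positive. This trace is the Ces\`aro limit of the traces of $\dot\Psi\Psi^m$.
\end{proof}

\begin{lemma}\label{nonzero}
For every ground state $\varphi$ there are arbitrarily long reduced words $w$ with $D_\varphi(w)\neq0$.
\end{lemma}

\begin{proof}
Let $U_A$ and $U_B$ be the ranges of $C_A$ and $C_B$ in $\mathbb{C}^k$. By \eqref{C},
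$$x_iU_B\subset U_A,\qquad y_jU_A\subset U_B,\qquad \ran\dot x_i\subset U_A,\qquad \ran\dot y_j\subset U_B.$$
For $\gamma=(i,j)$ let $K_\gamma$ and $\dot K_\gamma$ be the restrictions to $U_B$ of $y_jx_i$ and $\dot y_jx_i+y_j\dot x_i$. Form $\Psi$ and $\dot\Psi$ as in Lemma \ref{cp}, identifying operators on $U_B$ with matrices supported on $U_B$. The matrix $C_B$ is invertible on $U_B$, and $\Psi(C_B)=C_B$ by \eqref{C}.

We check the other assumption of Lemma \ref{cp}. By \eqref{C},
$$\dot\Psi(C_B)=E(YC_AYC_AY)+\sum_jy_j\,E(XC_BXC_BX)\,y_j.$$
Consider the positive matrices
\begin{align*}
Q_A&=E\big((XC_B-C_A)(1+X)(C_BX-C_A)\big),\\
Q_B&=E\big((YC_A-C_B)(1+Y)(C_AY-C_B)\big).
\end{align*}
Expanding them, and using \eqref{C} and $E(X)=E(Y)=0$, we find
\begin{align*}
Q_A&=E(XC_BXC_BX)+\sum_ix_iC_B^2x_i-C_A^2,\\
Q_B&=E(YC_AYC_AY)+\sum_jy_jC_A^2y_j-C_B^2.
\end{align*}
Consequently
\begin{equation}\label{key}
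\dot\Psi(C_B)=Q_B+\sum_jy_jQ_Ay_j+C_B^2-\Psi(C_B^2),
\end{equation}
and all terms are supported on $U_B$. Choose $c>0$ with $1+Y\geq c$. Then $Q_B\geq c\,(E(YC_A^2Y)+C_B^2)\geq cC_B^2$. A $\Psi$-invariant state $\omega$ vanishes on $C_B^2-\Psi(C_B^2)$. So \eqref{key} gives $\omega(\dot\Psi(C_B))\geq c\,\omega(C_B^2)>0$.

Now let $w=a_{i_1}b_{j_1}\cdots a_{i_m}b_{j_m}$ and $\gamma_l=(i_l,j_l)$. Each product in Lemma \ref{formula} has its range in $U_B$, so its trace can be computed on $U_B$:
$$iD_\varphi(w)=\sum_{l=1}^m\Tr(K_{\gamma_m}\cdots\dot K_{\gamma_l}\cdots K_{\gamma_1}).$$
The map $M\mapsto RMS^*$ has trace $\Tr(R)\overline{\Tr(S)}$. Hence the sum
$$\sum_{\gamma_1,\dots,\gamma_m}iD_\varphi(w)\,\overline{\Tr(K_{\gamma_m}\cdots K_{\gamma_1})}$$
is $m$ times the trace of $\dot\Psi\Psi^{m-1}$. By Lemma \ref{cp} it is nonzero for infinitely many $m$.
\end{proof}

\begin{cor}\label{push}
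For every $\ell$ there are a constant $c>0$ and a self-adjoint $h$ in the span of the reduced words of length greater than $\ell$, such that
$$\Lambda+\eta\,i[h,(1+Y)^{-1}]\geq c\eta$$
for all sufficiently small $\eta>0$.
\end{cor}

\begin{proof}
If there are no ground states, then $\Lambda$ is invertible and we take $h=0$. Otherwise let $W$ be the real vector space of self-adjoint elements of the indicated span. The functionals $D_\varphi|_W$ form a convex set, which is compact for pointwise convergence. The span is closed under adjoints, so by Lemma \ref{nonzero} this set does not contain $0$. By the Hahn--Banach theorem there are $h\in W$ and $c>0$ with $D_\varphi(h)\geq2c$ for all ground states $\varphi$.

Put $H=i[h,(1+Y)^{-1}]$. If the conclusion failed, there would be $\eta_n\downarrow0$ and states $\varphi_n$ with $\varphi_n(\Lambda)+\eta_n\varphi_n(H)<c\eta_n$. Since $\Lambda\geq0$, we would have $\varphi_n(H)<c$ and $\varphi_n(\Lambda)\rightarrow0$. A weak$^*$ cluster point would be a ground state with $D_\varphi(h)\leq c$, a contradiction.
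\end{proof}

We can now finish the special case.

\begin{prop}\label{special}
Let $\Lambda$ be as in \eqref{Lambda}, let $F\subset\cA$ be finite and let $\varepsilon>0$.

(I) There is a matrix model $\pi$ with $\pi(\Lambda)\geq0$ and $|\tr(\pi(x))-\tau(x)|<\varepsilon$ for $x\in F$.

(II) Suppose that $A$ and $B$ have unital trace preserving embeddings in $\M_{N_0}$. Then for all large $n$ there is a matrix model $\pi$ of size $nN_0$ with $\pi(\Lambda)\geq0$ and $\tr(\pi(x))=\tau(x)$ for $x\in F$.
\end{prop}

\begin{proof}
For self-adjoint $g\in\cA$ let $\theta_g:\cA\rightarrow\fA$ be the $*$-homomorphism which is the identity on $A$ and $\Ad(e^{ig})$ on $B$. Let $\partial:\cA\rightarrow\cA\otimes\cA$ be the derivation with $\partial a=0$ for $a\in A$ and $\partial b=i(1\otimes b-b\otimes1)$ for $b\in B$. If $\partial x=\sum x'\otimes x''$, put $\nabla x=\sum x''x'$. This is the cyclic gradient of Voiculescu's liberation derivation. For fixed $x$ we have $\theta_g(x)=x+\sum x'gx''+O(\|g\|^2)$, and hence
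\begin{equation}\label{taylor}
\tau(\theta_g(x))=\tau(x)+\tau(g\nabla x)+O(\|g\|^2).
\end{equation}
In particular $\nabla x$ is self-adjoint when $x$ is.

Choose self-adjoint $f_1,\dots,f_p$ whose span contains $F$, such that $g_j=\nabla f_j$, $1\leq j\leq s$, are orthonormal in $\fH$ and $\nabla f_j=0$ for $j>s$. Let $\ell$ bound the lengths of the reduced words occurring in the $g_j$. Take $h$ and $c$ from Corollary \ref{push}. Then $\tau(hg_j)=0$ for all $j\leq s$.

For small $\eta>0$ let $\mathcal B=\{t\in\mathbb{R}^s\ |\ |t|\leq\eta^{3/2}\}$ and $g(t)=\eta h+\sum_jt_jg_j$. Uniformly for $t\in\mathcal B$ we have
\begin{align*}
\theta_{g(t)}(\Lambda)&=\Lambda+\eta\,i[h,(1+Y)^{-1}]+O(\eta^{3/2}),\\
\tau(\theta_{g(t)}(f_j))&=\tau(f_j)+t_j+O(\eta^2)\qquad(j\leq s).
\end{align*}
Fix $\eta$ so small that for all $t\in\mathcal B$:

(a) $\theta_{g(t)}(\Lambda)\geq c\eta/2$.

(b) $|\tau(\theta_{g(t)}(x))-\tau(x)|\leq\varepsilon/2$ for $x\in F$.

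(c) The vector $\big(\tau(\theta_{g(t)}(f_j))-\tau(f_j)-t_j\big)_{j\leq s}$ has length at most $\eta^{3/2}/2$.

Let $\pi_n$ be the models \eqref{models}. In case (II) we take $D=\M_{N_0}$ and let $\rho_n$ be $n$ copies of its identity representation. Define $\pi_{n,t}$ to be $\pi_n$ on $A$ and $\Ad(e^{i\pi_n(g(t))})\circ\pi_n$ on $B$. Approximating the exponential by its Taylor polynomials, we get
$$\|\pi_{n,t}(P)\|\rightarrow\|\theta_{g(t)}(P)\|,\qquad \tr(\pi_{n,t}(x))\rightarrow\tau(\theta_{g(t)}(x))$$
for every polynomial $P$ and every $x\in\cA$. These functions of $t$ are Lipschitz with constants independent of $n$, so the convergence is uniform on $\mathcal B$.

Apply this to $P=R-\Lambda$, with $R$ a large constant. By (a), $\pi_{n,t}(\Lambda)\geq0$ for all large $n$ and all $t\in\mathcal B$. Together with (b) this proves (I).

For (II) put $m_n(t)=\big(\tr(\pi_{n,t}(f_j))-\tau(f_j)\big)_{j\leq s}$. By (c), for large $n$ the continuous map $t\mapsto t-m_n(t)$ sends $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point $t$. Then $\pi=\pi_{n,t}$ gives $f_1,\dots,f_s$ their correct traces.

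It remains to consider $j>s$. For a unitary $U$ of size $nN_0$ let $\sigma_U$ be the model which is $\rho_n$ on $A$ and $\Ad(U)\circ\rho_n$ on $B$. As in \eqref{taylor}, for self-adjoint $G$ the derivative of $u\mapsto\tr(\sigma_{e^{iuG}U}(f_j))$ at $0$ is $\tr(G\sigma_U(\nabla f_j))=0$. So $\tr(\sigma_U(f_j))$ does not depend on $U$. Taking $U=1$, we see that it does not depend on $n$ either. Taking $U=U_n$ and letting $n\rightarrow\infty$, we find that it equals $\tau(f_j)$. Since $\pi$ is one of the $\sigma_U$, the proof is complete.
\end{proof}

\section{The General Case}

We will show that any positive polynomial owes its positivity to a single element of the form \eqref{Lambda}. In the first two lemmas $(A,\tau_A)$ and $(B,\tau_B)$ may be arbitrary tracial $C^*$-probability spaces.

The first lemma is a version of Pisier's linearization (\cite{P18}). We include its short proof.

\begin{lemma}\label{lin}
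For every self-adjoint polynomial $P$ there are $k$ and self-adjoint $L_A\in\M_k\otimes A$, $L_B\in\M_k\otimes B$ such that, for every unital $*$-representation $\pi$ of $\cA$,
$$\pi(P)\geq0\quad\Longleftrightarrow\quad\pi(L_A+L_B)\geq0.$$
\end{lemma}

\begin{proof}
Write $P=\sum_g(c_g\otimes g+c_g^*\otimes g^*)$, where $g$ runs over a finite list of words whose letters are unitaries of $A$ or of $B$. The empty word is allowed. Suppose that one of them is $g=vw$ with $v$ and $w$ nonempty. Put $R=c_g^*\otimes v^*-1\otimes w$. Then
$$c_g\otimes g+c_g^*\otimes g^*=(c_gc_g^*+1)\otimes1-R^*R.$$
So $P=P'-R^*R$, where $P'$ is obtained from $P$ by replacing the term of $g$ with a constant. In every representation, $P$ is positive if and only if
$$\begin{pmatrix}P'&R^*\\ R&1\end{pmatrix}$$
is positive. The new polynomial has the same form, with $g$ replaced by $v$, $w$ and the empty word. The number $\sum_g\max(|g|-1,0)$ has dropped by one. After finitely many steps all words have length at most one.
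\end{proof}

The second lemma is operator valued subordination at a real point, followed by a limit. It is closely related to Lehner's formula for the norm (\cite{L99}).

\begin{lemma}\label{schur}
Let $L_A\in\M_k\otimes A$ and $L_B\in\M_k\otimes B$ be self-adjoint, with $L=L_A+L_B\geq0$ in $\M_k\otimes\fA$. Then there are positive $T_A\in\M_k\otimes A$, $T_B\in\M_k\otimes B$ and $Z\in\M_k$ such that $L=T_A+T_B-Z$ and
\begin{equation}\label{cert}
Z^{1/2}E\big((T_A+\delta)^{-1}\big)Z^{1/2}\leq1,\qquad Z^{1/2}E\big((T_B+\delta)^{-1}\big)Z^{1/2}\leq1
\end{equation}
for all $\delta>0$.
\end{lemma}

\begin{proof}
Assume first that $L$ is invertible. Write $\fH=\mathbb{C}\Omega\oplus\fH^A\oplus\fH^B$, where $\fH^A$ and $\fH^B$ are spanned by the reduced words whose \emph{rightmost} letter is in $A^\circ$ and in $B^\circ$ respectively. We suppress the factor $\mathbb{C}^k$ from the notation.

The space $\fH^B$ is invariant for $A$, and $\mathbb{C}\Omega\oplus\fH^B$ is invariant for $B$. So $L$ has no matrix entries between $\fH^A$ and $\fH^B$. Let $L^B$ be the compression of $L$ to $\fH^B$, and let $N_B$ be the entry of $L$ from $\mathbb{C}\Omega$ to $\fH^B$. Put
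$$\Sigma_B=E(L_B)-N_B^*(L^B)^{-1}N_B\in\M_k,$$
and define $\Sigma_A$ symmetrically. The Schur complement of $L$ on $\mathbb{C}\Omega$ is then $Z=\Sigma_A+\Sigma_B$.

Right multiplication by $A$ identifies $\fH$ with $(\mathbb{C}\Omega\oplus\fH^B)\otimes L^2(A)$. Here $B$ acts on the first factor. The algebra $A$ acts on the first factor of $\fH^B\otimes L^2(A)$, and by left multiplication on $\Omega\otimes L^2(A)$. Hence the Schur complement of $L$ on $\Omega\otimes L^2(A)$ is left multiplication by $T_A=L_A+\Sigma_B$.

Both Schur complements are positive and invertible, and their inverses are the corresponding compressions of $L^{-1}$. Therefore $E(T_A^{-1})=Z^{-1}$. In the same way $T_B=L_B+\Sigma_A$ is positive and $E(T_B^{-1})=Z^{-1}$. This gives \eqref{cert}, and clearly $L=T_A+T_B-Z$. Note also that $-\|L_A\|\leq\Sigma_B\leq\|L_B\|$, and symmetrically for $\Sigma_A$.

In general, apply this with $L_A+\frac1n$ in place of $L_A$. Pass to a subsequence along which the matrices $\Sigma_A$ and $\Sigma_B$ converge. All assertions of the lemma are preserved in the limit.
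\end{proof}

\begin{lemma}\label{normal}
Let $A$ and $B$ be finite dimensional, and let $T_A,T_B,Z$ be positive and satisfy \eqref{cert}. Then
\begin{equation}\label{psatz}
T_A+T_B-Z=V^*\Lambda V+R_A+R_B,
\end{equation}
where $V$ is a scalar matrix, $\Lambda$ is of the form \eqref{Lambda} and of size at most $k$, and $R_A\in\M_k\otimes A$, $R_B\in\M_k\otimes B$ are positive.
\end{lemma}

\begin{proof}
If $Z=0$, take $V=0$ and $\Lambda=1$. Otherwise let $V$ be $Z^{1/2}$, regarded as a map onto its range. Then $V^*V=Z$.

As $\delta\downarrow0$, the elements $V(T_A+\delta)^{-1}V^*$ increase and their expectations stay below $1$. Since $A$ is finite dimensional and $\tau_A$ is faithful, they have a limit $S$. Put $X=S-E(S)$. Then $E(X)=0$ and
$$1+X\geq S\geq V(T_A+\delta)^{-1}V^*.$$
Since $V$ is onto, $1+X$ is positive and invertible. The last inequality says that $(1+X)^{-1/2}V(T_A+\delta)^{-1/2}$ is a contraction, so $V^*(1+X)^{-1}V\leq T_A+\delta$. Hence $R_A=T_A-V^*(1+X)^{-1}V$ is positive. Define $Y$ and $R_B$ in the same way.
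\end{proof}

The next statement also follows from known algebraicity results for spectral measures (see \cite{SS15}). The lemmas above give a direct proof.

\begin{cor}\label{bands}
If $A$ and $B$ are finite dimensional, the spectrum of a self-adjoint polynomial $P$ has finitely many components.
\end{cor}

\begin{proof}
A real number $\lambda$ lies outside $\spec(P)$ if and only if $(P-\lambda)^2-\delta\geq0$ for some $\delta>0$. Apply the procedure of Lemma \ref{lin} to this family, with one fixed list of words. We obtain $L(\lambda,\delta)$, depending polynomially on $\lambda$ and $\delta$.

By Lemmas \ref{ground}, \ref{schur} and \ref{normal}, $L(\lambda,\delta)$ is positive if and only if it can be written as the right side of \eqref{psatz}. This is an existential semialgebraic condition in finitely many real variables. By the Tarski--Seidenberg theorem $\spec(P)$ is a semialgebraic subset of $\mathbb{R}$.
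\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $d\geq2$, and we first reduce to two factors. Let $A=A_1\otimes\dots\otimes A_d$ with the product trace, and let $B=\mathbb{C}[\mathbb{Z}_d]$ with its canonical trace and generator $u$. As in Lemma 3.1 of \cite{I06}, the algebras $u^iA_iu^{-i}$, $1\leq i\leq d$, are free in the reduced free product of $A$ and $B$. Indeed, a reduced word in them is a reduced word in $A$ and $B$.

By Lemma \ref{DR} this embeds $\fA$ in the product of $A$ and $B$. The embedding preserves traces and spectra and takes polynomials to polynomials. If the weights of the $\tau_i$ are rational, then $A$ and $B$ have unital trace preserving embeddings in some $\M_{N_0}$. So it is enough to treat the product of $A$ and $B$.

By Corollary \ref{bands} each $\spec(P_j)$ has finitely many bounded gaps $(s,t)$. Let $P$ be the direct sum of the polynomials
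$$P_j-\min\spec(P_j),\qquad\max\spec(P_j)-P_j,\qquad(P_j-s)(P_j-t),$$
taken over all $j$ and all these gaps. Then $P\geq0$, and every model with $\pi(P)\geq0$ satisfies (1).

Let $L=L_A+L_B$ be given by Lemma \ref{lin}. It is positive in $\M_k\otimes\fA$. By Lemmas \ref{schur} and \ref{normal},
$$L=V^*\Lambda V+R_A+R_B.$$
This is an identity in $\M_k\otimes\cA$, and $R_A$, $R_B$ are positive in every model. So $\pi(\Lambda)\geq0$ implies $\pi(L)\geq0$, and hence $\pi(P)\geq0$. Proposition \ref{special} provides such a model satisfying (2), or (2$'$) in the rational case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fp}]
Suppose that $\fA$ is presented by the relations $\|P_j\|\leq c_j$. Given $x\in\cA$ and $\varepsilon>0$, apply \eqref{norms} to $x$ and to all $P_j$. The resulting model satisfies the relations, so it extends to $\fA$, and $\|\pi(x)\|\geq\|x\|-\varepsilon$. Thus the direct sum of all finite dimensional representations of $\fA$ is isometric on $\cA$, and hence on $\fA$. But they all vanish on the infinite dimensional simple ideal from Theorem \ref{Iv}.
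\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
Choose a free subgroup $\Gamma_0$ of finite index $m$ in $\Gamma$, and embed it in $\mathbb{Z}_2*\mathbb{Z}_3$. A choice of coset representatives gives trace preserving embeddings
$$C^*_r(\Gamma)\subset\M_m\otimes C^*_r(\Gamma_0)\subset\M_m\otimes C^*_r(\mathbb{Z}_2*\mathbb{Z}_3),$$
which take group elements to polynomials. Apply Theorem \ref{main} to the images of the $P_j$, with $F$ the set of entries of the images of the elements of $S$.

For a graph, choose a spanning tree. The adjacency operator of the universal cover becomes a self-adjoint matrix over the group algebra of the fundamental group, which is free. Its image in a finite dimensional unitary representation is a twisted adjacency matrix.
\end{proof}

For Theorem \ref{sa} we need the quadrature theorem of Richter and Tchakaloff (see \cite{BT06}). Given finitely many integrable functions on a probability space and a set of full measure, it provides a finitely supported probability measure on that set which gives these functions the same integrals.

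\begin{proof}[Proof of Theorem \ref{sa}]
Again we may assume $d\geq2$. Let $K=\prod_i\spec(x_i)$ and let $\mu$ be the product of the distributions of the $x_i$. As above, realize the $x_i$ as polynomials in the reduced free product of $A=(C(K),\mu)$ and $B=\mathbb{C}[\mathbb{Z}_d]$. Apply Lemmas \ref{lin} and \ref{schur} to the direct sum of the $P_j(x_1,\dots,x_d)$. We get $L=T_A+T_B-Z$ satisfying \eqref{cert}.

By monotone convergence,
$$S(z)=\lim_{\delta\downarrow0}Z^{1/2}(T_A(z)+\delta)^{-1}Z^{1/2}$$
is finite for almost every $z\in K$, and $\int S\,d\mu\leq1$. By freeness, the prescribed joint moments are determined by the integrals of finitely many continuous functions on $K$. Choose a finitely supported probability measure $\nu$, carried by the set where $S$ is finite, which gives these functions and the entries of $S$ the same integrals as $\mu$.

Restrict the functions in $A$ to the support of $\nu$. This replaces $A$ by a finite dimensional quotient with a faithful trace. The prescribed moments are unchanged, and \eqref{cert} still holds because $\int S\,d\nu\leq1$. Lemma \ref{normal} and Proposition \ref{special} give a model of the new free product in which $L$ is positive and these moments are approximately correct. Compose it with the restriction map, and let $X_i$ be the image of $x_i$. Lemma \ref{lin} gives $P_j(X_1,\dots,X_d)\geq0$.
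\end{proof}

Finally we show that the finite list in Corollary \ref{groups} cannot be replaced by a finite dimensional space of polynomials. For strong convergence this replacement costs nothing, by compactness.

\begin{prop}\label{sharp}
Let $a,b$ be the generators of $F_2$, and let $\mathcal S=\Span\{1,a^{\pm1},b^{\pm1}\}\subset C^*_r(F_2)$. For every finite dimensional unitary representation $\pi$ of $F_2$ there is a positive $P\in\M_2\otimes\mathcal S$ such that $\pi(P)$ is not positive.
\end{prop}

\begin{proof}
Suppose that $\pi$ is $2$-positive on $\mathcal S$. Replacing $\pi$ by $\pi\oplus\pi$, we may assume that its dimension is at least $2$. Let $\xi_1,\xi_2$ be orthonormal eigenvectors of $\pi(a)$. The compression of $\pi|_{\mathcal S}$ to their span is a unital $2$-positive map into $\M_2$, so it is completely positive.

By the theorems of Arveson and Stinespring there are a representation $\sigma$ of $C^*_r(F_2)$ and unit vectors $\eta_1,\eta_2$ with $\langle\sigma(x)\eta_s,\eta_t\rangle=\langle\pi(x)\xi_s,\xi_t\rangle$ for $x\in\mathcal S$. Since $|\langle\sigma(a)\eta_s,\eta_s\rangle|=1$, the $\eta_s$ are eigenvectors of $\sigma(a)$.

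The elements $a^jba^{-j}$ are free generators of a subgroup, so $\|\sum_{j=1}^m\zeta_ja^jba^{-j}\|\leq2\sqrt m$ for scalars $\zeta_j$ of modulus one (\cite{AO76}). A suitable choice of the $\zeta_j$ gives $m|\langle\sigma(b)\eta_s,\eta_t\rangle|\leq2\sqrt m$ for all $m$. Hence all entries of $\pi(b)$ in an orthonormal eigenbasis of $\pi(a)$ are zero. This is impossible for a unitary.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AO76} C.\ Akemann, P.\ Ostrand,
{\em Computing Norms in Group $C^*$-Algebras,}
Amer.\ J.\ Math. {\bf 98}, 1976, 1015-1047.
\bibitem{A82} D.\ Avitzour,
{\em Free Products of $C^*$-Algebras,}
Trans.\ Amer.\ Math.\ Soc. {\bf 271}, 1982, 423-435.
\bibitem{BT06} C.\ Bayer, J.\ Teichmann,
{\em The Proof of Tchakaloff's Theorem,}
Proc.\ Amer.\ Math.\ Soc. {\bf 134}, 2006, 3035-3040.
\bibitem{BC19} C.\ Bordenave, B.\ Collins,
{\em Eigenvalues of Random Lifts and Polynomials of Random Permutation Matrices,}
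Ann.\ of Math. {\bf 190}, 2019, 811-875.
\bibitem{CGTV} C.-F.\ Chen, J.\ Garza-Vargas, J.\ Tropp, R.\ van Handel,
{\em A New Approach to Strong Convergence,}
arXiv:2405.16026.
\bibitem{CE77} M.\ D.\ Choi, E.\ Effros,
{\em Injectivity and Operator Spaces,}
J.\ Funct.\ Anal. {\bf 24}, 1977, 156-209.
\bibitem{CM14} B.\ Collins, C.\ Male,
{\em The Strong Asymptotic Freeness of Haar and Deterministic Matrices,}
Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er. {\bf 47}, 2014, 147-163.
\bibitem{D98} K.\ Dykema,
{\em Faithfulness of Free Product States,}
J.\ Funct.\ Anal. {\bf 154}, 1998, 323-329.
\bibitem{D99} K.\ Dykema,
{\em Simplicity and the Stable Rank of Some Free Product $C^*$-Algebras,}
Trans.\ Amer.\ Math.\ Soc. {\bf 351}, 1999, 1-40.
\bibitem{DR98} K.\ Dykema, M.\ R{\o}rdam,
{\em Projections in Free Product $C^*$-Algebras,}
Geom.\ Funct.\ Anal. {\bf 8}, 1998, 1-16.
\bibitem{ELN} G.\ Elliott, C.\ G.\ Li, Z.\ Niu,
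{\em Classification of Reduced Free Products of Nuclear $C^*$-Algebras,}
arXiv:2610.36459.
\bibitem{FNT14} T.\ Fritz, T.\ Netzer, A.\ Thom,
{\em Can You Compute the Operator Norm?,}
Proc.\ Amer.\ Math.\ Soc. {\bf 142}, 2014, 4265-4276.
\bibitem{H97} U.\ Haagerup,
{\em On Voiculescu's $R$- and $S$-Transforms for Free Non-Commuting Random Variables,}
Fields Inst.\ Commun. {\bf 12}, 1997, 127-148.
\bibitem{HST06} U.\ Haagerup, H.\ Schultz, S.\ Thorbj{\o}rnsen,
{\em A Random Matrix Approach to the Lack of Projections in $C^*_{red}(F_2)$,}
Adv.\ Math. {\bf 204}, 2006, 1-83.
\bibitem{HT05} U.\ Haagerup, S.\ Thorbj{\o}rnsen,
{\em A New Application of Random Matrices: $Ext(C^*_{red}(F_2))$ Is Not a Group,}
Ann.\ of Math. {\bf 162}, 2005, 711-775.
\bibitem{HPS18} C.\ Hall, D.\ Puder, W.\ Sawin,
{\em Ramanujan Coverings of Graphs,}
Adv.\ Math. {\bf 323}, 2018, 367-410.
\bibitem{HMY} J.\ Huang, T.\ McKenzie, H.-T.\ Yau,
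{\em Ramanujan Property and Edge Universality of Random Regular Graphs,}
arXiv:2412.20263.
\bibitem{I06} N.\ Ivanov,
{\em Reduced Free Products of Finite Dimensional $C^*$-Algebras,}
arXiv preprint, October 2006.
\bibitem{L99} F.\ Lehner,
{\em Computing Norms of Free Operators with Matrix Coefficients,}
Amer.\ J.\ Math. {\bf 121}, 1999, 453-486.
\bibitem{MSS15} A.\ Marcus, D.\ Spielman, N.\ Srivastava,
{\em Interlacing Families I: Bipartite Ramanujan Graphs of All Degrees,}
Ann.\ of Math. {\bf 182}, 2015, 307-325.
\bibitem{MO20} S.\ Mohanty, R.\ O'Donnell,
{\em $X$-Ramanujan Graphs,}
Proc.\ ACM-SIAM Symposium on Discrete Algorithms, 2020.
\bibitem{P01} W.\ Paschke,
{\em Pure Eigenstates for the Sum of Generators of the Free Group,}
Pacific J.\ Math. {\bf 197}, 2001, 151-171.
\bibitem{P18} G.\ Pisier,
{\em On a Linearization Trick,}
Enseign.\ Math. {\bf 64}, 2018, 315-326.
\bibitem{SZ84} P.\ Seymour, T.\ Zaslavsky,
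{\em Averaging Sets: A Generalization of Mean Values and Spherical Designs,}
Adv.\ Math. {\bf 52}, 1984, 213-240.
\bibitem{SS15} D.\ Shlyakhtenko, P.\ Skoufranis,
{\em Freely Independent Random Variables with Non-Atomic Distributions,}
Trans.\ Amer.\ Math.\ Soc. {\bf 367}, 2015, 6267-6291.
\bibitem{V85} D.\ Voiculescu,
{\em Symmetries of Some Reduced Free Product $C^*$-Algebras,}
Lecture Notes in Mathematics {\bf 1132}, Springer-Verlag, 1985, 556-588.
\bibitem{V91} D.\ Voiculescu,
{\em Limit Laws for Random Matrices and Free Products,}
Invent.\ Math. {\bf 104}, 1991, 201-220.
\end{thebibliography}
\end{document}
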